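\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Gsc}{G^{\mathrm{sc}}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}

\title{Stable cohomology of semisimple groups}
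\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the values of characteristic classes of a complex semisimple group $G$ on torsors over function fields, that is, the stable cohomology of $G$ in the sense of Bogomolov. We prove that such a value depends only on the restriction of the class to a maximal torus and on the Tits class of the torsor. No primes are excluded. We then compute the stable cohomology with $\Q/\Z$-coefficients of every simple group of type $A$ or $C$, in all degrees. For $\PGL_n$, with $n$ arbitrary, only the multiples of the Brauer class survive in positive degrees, and the analogous statement holds in every complex oriented cohomology theory. As an application we show that no characteristic class obstructs the stable rationality of the field of matrix invariants.
\end{abstract}

\tableofcontents

\section{Introduction}

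Let $G$ be a complex linear algebraic group. A cohomology class of the classifying space $BG$ assigns a Galois cohomology class to every $G$-torsor over a field containing $\C$. This is the most accessible source of cohomological invariants. For finite groups it is also the source of the classical obstructions to the rationality of quotients $V/G$. Many classes, however, vanish on all torsors over fields, and Bogomolov \cite{Bog92} introduced stable cohomology to measure what remains.

For a connected group, the first difficulty in computing it is that the cohomology of $BG$ is often unknown. This is so for $\PGL_n$, where the answer is intricate already for prime $n$ \cite{Vis} and only partial information is available in general \cite{Gu}. In this paper we avoid the cohomology of $BG$ and work with the topology of a small Zariski open subset of the base of the torsor. By the norm residue theorem, such open subsets behave in the limit like a space whose cohomology is torsion-free and whose Chern characters have no denominators. These two properties lead to a structure theorem for all semisimple groups, and to a complete answer in types $A$ and $C$.

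\subsection{Stable cohomology}

Let $F$ be a finitely generated extension of $\C$ and let $P$ be a $G$-torsor over $F$. It extends to a torsor over some smooth affine variety $U$ with function field $F$. Hence a class $x\in H^j(BG,A)$ has a value
\[
x(P)\in H^j(F,A):=\varinjlim_U H^j(U(\C),A),
\]
where $U$ is allowed to shrink. If $A$ is a torsion group, the target is the Galois cohomology of $F$.

\begin{defn}
The class $x$ is \emph{stably trivial} if $x(P)=0$ for all $F$ and $P$. The \emph{stable cohomology} $H^j_s(G,A)$ is the quotient of $H^j(BG,A)$ by the stably trivial classes.
\end{defn}

For torsion coefficients it is enough to test a versal torsor \cite[Part I, Theorem 12.3]{GMS}. Thus $H^j_s(G,A)$ is the image of $H^j(BG,A)$ in $H^j(\C(V)^G,A)$, where $V$ is any generically free representation.

The problem of computing these groups goes back to \cite{Bog92}. The closest earlier results are those of Bogomolov \cite{Bog07} and Tezuka--Yagita \cite{TY}, who treat a number of Lie groups with $\Z/p$-coefficients, among them simply connected groups and $\PGL_p$. Finite groups of Lie type are studied in \cite{BPT}. To our knowledge, the stable cohomology of $\PGL_n$ for general $n$ had not been determined. This case is of special interest, because $\C(V)^{\PGL_n}$ is stably isomorphic to the field of invariants of pairs of $n\times n$ matrices. Saltman proved that its unramified cohomology vanishes in degrees $2$ and $3$ \cite{Sal85,Sal97}, and stable cohomology is the first place to look for unramified classes of higher degree.

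\subsection{Dependence on the Tits class}

From now on $G$ is connected and semisimple, with maximal torus $T$ and simply connected cover $\Gsc$. The \emph{Tits class} $\tau(P)\in H^2(F,\pi_1G)$ is the value on $P$ of the tautological class in $H^2(BG,\pi_1G)$. It is the obstruction to lifting $P$ to $\Gsc$.

\begin{thm}\label{thm:general}
Let $P$ and $P'$ be $G$-torsors over $F$, and let $x\in H^j(BG,A)$.
\begin{enumerate}
\item If $x$ restricts to zero on $BT$, then $x(P)=0$. Here $A$ is any abelian group. In particular, stable cohomology vanishes in odd degrees.
\item Let $A=\Z/N$ or $\Q/\Z$. If $\tau(P)=\tau(P')$, then $x(P)=x(P')$.
\end{enumerate}
\end{thm}

Taking $P'$ trivial, we see that all characteristic classes of positive degree vanish on torsors that lift to $\Gsc$. This includes a uniform proof of the vanishing of stable cohomology for simply connected groups (compare \cite{Bog07,TY}). The argument does not use the classification and applies, for instance, to $E_8$ at the prime $2$.

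\subsection{Groups of types \texorpdfstring{$A$ and $C$}{A and C}}

A simple group of type $A$ or $C$ has the form $H/\mu_m$, where $H$ is $\SL_n$ or $\Sp_n\subset\SL_n$ and $\mu_m\subset H$ is central. Its Tits class $\alpha\in H^2(F,\Z/m)$ is the Brauer class of a central simple algebra of degree $n$. The Pontryagin powers of $\alpha$ give classes $\wp_k\in H^{2k}(BG,\Q/\Z)$; see Construction \ref{constr:pontryagin}.

\begin{thm}\label{thm:AC}
Let $G=H/\mu_m$ with $H=\SL_n$ or $\Sp_n$. Let $k\ge1$ and put $g_k=\gcd(m^k,n)$. Then $H^{2k}_s(G,\Q/\Z)$ is generated by $\wp_k$ and is cyclic of order
\[
N_k=\frac{g_k}{\gcd\bigl(g_k,\ (k-1)!\,m^{k-1}\bigr)}.
\]
\end{thm}

\begin{ex}
For $\PGL_n$ we get $N_1=n$ and $N_k=1$ for all $k\ge2$. For $\SL_{p^r}/\mu_p$ we get $N_k=p$ if $k\le\min(p,r)$, and $N_k=1$ otherwise. For $\Sp_n/\mu_2$ we get a copy of $\Z/2$ in degree $2$, another one in degree $4$ if $4\mid n$, and nothing in higher degrees.
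\end{ex}

For $\PGL_n$ one gains nothing by passing to $K$-theory, Morava $K$-theory or complex cobordism.

\begin{thm}\label{thm:MU}
Let $E$ be a module spectrum over $\MU$ and let $x\in\wt E^j(B\PGL_n)$. Then $x$ vanishes on all torsors over finitely generated extensions of $\C$ if and only if it vanishes on the generator $S^2\to B\PGL_n$ of $\pi_2$. In particular, $H^j_s(\PGL_n,A)=0$ for every $n$, every abelian group $A$ and every $j\ne0,2$.
\end{thm}

\begin{rem}
These results do not decide whether the field of matrix invariants is stably rational. They also do not determine all cohomological invariants of $\PGL_n$, since not every invariant is a characteristic class (Remark \ref{rem:RST}). For non-simply connected groups of other types we prove Theorem \ref{thm:general}, but we do not compute the orders of the stable cohomology groups.
\end{rem}

The proofs go as follows.

\textit{Step 1. Integrality.} Modulo any integer, the cohomology of $F$ is pulled back from tori. We deduce that the Chern character of every topological vector bundle becomes integral at the generic point.

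\textit{Step 2. Topological lifts.} Since $H^3(F,\Z)$ is torsion-free, $P$ lifts topologically to a central extension of $G$ with simply connected derived group. Rationally, the lift is described by a single class of degree $2$, which lifts $\tau(P)$.

\textit{Step 3. The flag variety.} The topological $K$-theory of the twisted flag variety $X$ of $P$ is generated by line bundles. Their Chern characters, and hence the lattice $H^*(X,\Z)$, depend only on $\tau(P)$. The class $x(P)$ can be read off from this lattice, which proves Theorem \ref{thm:general}.

\textit{Step 4. Differentiation.} In types $A$ and $C$ a characteristic class is a rational polynomial in the Chern classes of the lift. As it is independent of the lift, its derivative along the center is integral. Together with Step 1 this leaves only the Pontryagin powers.

The torsion-freeness used above is due to Bloch--Srinivas \cite{BS} and Colliot-Th\'el\`ene--Voisin \cite{CTV}. The Atiyah--Hirzebruch spectral sequence at the generic point also appears in the recent preprint \cite{HB}. The description of $K$-theory in Step 3 is a topological counterpart of a theorem of Panin \cite{Pan}. Constraints on Brauer classes coming from topological $K$-theory and twisted Chern characters are familiar from the period-index problem \cite{AW,Hot,dJP}. For divided powers in Milnor $K$-theory see \cite{Kah,Via}.

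\subsection{Plan of the paper}

Section \ref{sec:generic} treats cohomology theories at the generic point. In Section \ref{sec:flag} we compute the cohomology of twisted flag varieties and prove Theorem \ref{thm:general}. Theorems \ref{thm:AC} and \ref{thm:MU} are proved in Section \ref{sec:AC}, and Section \ref{sec:applications} contains applications.

\subsection{Notations and conventions}

\begin{enumerate}
\item The field $F$ is finitely generated over $\C$, of transcendence degree $d$. The letter $U$ denotes a nonempty affine open subset of a fixed smooth model of $F$. The space $U(\C)$ has the homotopy type of a finite complex and has no cohomology above degree $d$. We use the same notation for a variety and for its space of complex points.
\item For a spectrum $E$ we put $E^*=E^*(\mathrm{pt})$ and $E^*(F)=\varinjlim_U E^*(U)$. Filtered colimits are exact, so the usual long exact sequences and spectral sequences pass to the limit. Periodic complex topological $K$-theory is denoted by $K$.
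\item For a torus $S$ we write $X^*(S)$ for its characters and $X_*(S)=\pi_1S$ for its cocharacters. We identify $\mu_N$ with $\Z/N$ by means of $e^{2\pi i/N}$.
\end{enumerate}

\section{Cohomology theories at the generic point}\label{sec:generic}

In this section we first recall what the norm residue theorem says about the singular cohomology of $F$. We then describe its $K$-theory and complex cobordism.

\subsection{Singular cohomology}

For $f_1,\dots,f_j\in F^\times$, the \emph{symbol} $(f_1,\dots,f_j)\in H^j(F,\Z)$ is the pullback of the standard generator of $H^j((\C^\times)^j,\Z)$. Let $\Sigma^j\subset H^j(F,\Z)$ be the subgroup generated by symbols. We use the following theorem of Rost and Voevodsky.

\begin{thm}[\cite{Voe}]\label{thm:BK}
For all $j\ge0$ and $N\ge1$ the map $\Sigma^j\to H^j(F,\Z/N)$ is surjective.
\end{thm}

\begin{cor}[\cite{BS,CTV}]\label{cor:torsionfree}
The group $H^j(F,\Z)$ is torsion-free, and $H^j(F,\Z)=\Sigma^j+N\cdot H^j(F,\Z)$ for every $N\ge1$. Moreover, $H^j(F,A)=H^j(F,\Z)\otimes A$ for every abelian group $A$.
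\end{cor}

\begin{proof}
Reduction modulo $N$ is surjective in every degree, so all integral Bockstein maps vanish. This gives the first two assertions. The last one follows from the universal coefficient formula, whose Tor-term vanishes in the limit.
\end{proof}

In particular $H^j(F,\Q/\Z)=H^j(F,\Q)/H^j(F,\Z)$, and $H^j(F,\Z/N)$ embeds in this group. We call a rational class \emph{integral} if it lies in $H^*(F,\Z)$.

\subsection{\texorpdfstring{$K$}{K}-theory and complex cobordism}

For $E=K$ or $\MU$ we have the multiplicative Chern--Dold character
\[
\ch\colon E^r(F)\longrightarrow\bigoplus_{j=0}^d H^j(F,\Q)\otimes E^{r-j}.
\]

\begin{prop}\label{prop:lattice}
For $E=K$ or $\MU$ the map $\ch$ is injective, and its image is $L:=\bigoplus_j H^j(F,\Z)\otimes E^{r-j}$.
\end{prop}

\begin{proof}
The second page of the limit Atiyah--Hirzebruch spectral sequence is $H^*(F,\Z)\otimes E^*$, which is torsion-free. The differentials vanish rationally, hence they vanish. It follows that $\ch$ is injective and that its image $M$, filtered by cohomological degree, has the same associated graded as $L$. The filtration is finite, so it suffices to show that $M\subset L$.

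First, there is an integer $N\ge1$ with $NM\subset L$. For $K$-theory one can take $N=(d+1)!$. For $\MU$ the character factors through $\bigoplus_jH^j(F,H_{j-r}(\MU,\Z))$. Each group $\pi_i\MU$ has finite index in $H_i(\MU,\Z)$, and only finitely many $i$ occur.

Next, put $\Sigma=\bigoplus_j\Sigma^j\otimes E^{r-j}\subset L$. The suspension class in $\wt E^1(\C^\times)$ has character equal to the generator of $H^1(\C^\times,\Z)$. Taking products of its pullbacks, we get $\Sigma\subset M$. By Corollary \ref{cor:torsionfree}, the leading term of any element of $M$ is the sum of an element of $\Sigma$ and $N$ times the leading term of another element of $M$. Descending induction on the filtration now gives $M=\Sigma+NM\subset L$.
\end{proof}

\begin{cor}\label{cor:ch}
Let $V$ be a topological complex vector bundle on some $U$. Then $\ch_k(V)\in H^{2k}(F,\Q)$ is integral for every $k$. In particular, $a^k/k!$ is integral for every $a\in H^2(F,\Z)$.
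\end{cor}

\begin{proof}
The first assertion is contained in Proposition \ref{prop:lattice}. For the second, apply it to a topological line bundle with first Chern class $a$.
\end{proof}

From now on we identify $\MU^*(F)$ with $H^*(F,\Z)\otimes\MU^*$ by means of $\ch$.

\begin{cor}\label{cor:modules}
For a module spectrum $E$ over $\MU$, multiplication induces an isomorphism $H^*(F,\Z)\otimes E^*\simeq E^*(F)$.
\end{cor}

\begin{proof}
By Corollary \ref{cor:torsionfree}, the left hand side is the second page of the limit Atiyah--Hirzebruch spectral sequence for $E$. Each of its elements is a permanent cycle, represented by its image under multiplication. So the map is an isomorphism on the graded pieces of a finite filtration.
\end{proof}

\section{Twisted flag varieties}\label{sec:flag}

In this section we prove Theorem \ref{thm:general}. In Section \ref{ssec:lifts} we lift a torsor topologically to a central extension of $G$. In Section \ref{ssec:flag} we use the lift to locate the integral cohomology of its flag variety inside the rational cohomology. The theorem is deduced in Section \ref{ssec:proof}.

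\subsection{Topological lifts}\label{ssec:lifts}

\begin{lem}\label{lem:rational}
If $x\in H^j(BG,\Q)$ with $j>0$, then $x(P)=0$ for every $G$-torsor $P$ over $F$.
\end{lem}

\begin{proof}
After shrinking $U$, the torsor becomes trivial on a finite \'etale cover of $U$. Pullback to a finite cover is injective on rational cohomology.
\end{proof}

\begin{construction}\label{constr:extension}
Let $C$ be the kernel of $\Gsc\to G$. Embed $C$ in a torus $Z$ and put $S=Z/C$. Let $\wt G$ be the quotient of $\Gsc\times Z$ by the antidiagonal copy of $C$. We have exact sequences
\[
1\to Z\to\wt G\to G\to1,\qquad 1\to\Gsc\to\wt G\to S\to1,
\]
and $\wt G\to G\times S$ is an isogeny. Thus $\pi_1\wt G=X_*(S)$ and $\pi_1G=X_*(S)/X_*(Z)$.

A \emph{topological lift} of $P$ is a topological principal $\wt G$-bundle $\wt P$ on some $U$ whose associated $G$-bundle is $P$. Its \emph{class} $b\in H^2(F,X_*(S))$ is the value on $\wt P$ of the tautological class in $H^2(B\wt G,\pi_1\wt G)$. By naturality, $b$ maps to $\tau(P)$.
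\end{construction}

\begin{lem}\label{lem:lift}
Topological lifts exist. Moreover, every $b\in H^2(F,X_*(S))$ that maps to $\tau(P)$ is the class of a topological lift of $P$.
\end{lem}

\begin{proof}
The obstruction to lifting is the value on $P$ of a class in $H^3(BG,X_*(Z))$. This value is torsion by Lemma \ref{lem:rational}, hence zero by Corollary \ref{cor:torsionfree}. So a lift exists after shrinking $U$.

Twisting it by a topological $Z$-bundle with Chern class $\beta\in H^2(F,X_*(Z))$ gives another lift of $P$ and adds $\beta$ to its class. Any two preimages of $\tau(P)$ differ by such a $\beta$.
\end{proof}

\subsection{The cohomology lattice}\label{ssec:flag}

Let $B\subset G$ be a Borel subgroup containing $T$, and put $Y=G/B$. We use the following classical facts.
\begin{itemize}
\item The groups $H^*(Y,\Z)$ and $K^*(Y)$ are free and concentrated in even degrees.
\item (Borel) The characteristic map $c\colon H^*(BT,\Q)=\Sym X^*(T)_\Q\to H^*(Y,\Q)$ is surjective. Its kernel is the ideal generated by $H^{>0}(BG,\Q)$.
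\item (\cite{Pit}) The group $K^0(Y)$ is generated by the line bundles attached to characters of the maximal torus of $\Gsc$.
\end{itemize}

Extend $P$ to a torsor $P_U$ over $U$. Then $X_U=P_U/B$ is a fiber bundle over $U$ with fiber $Y$. We write $E^*(X)=\varinjlim_U E^*(X_U)$. The $B$-torsor $P_U\to X_U$ defines a map $X_U\to BT$ lying over the classifying map $U\to BG$.

\begin{lem}\label{lem:leray}
The map $H^*(F,\Z)\to H^*(X,\Z)$ is injective, with torsion-free cokernel. Consequently $H^*(X,\Z)$ is torsion-free, and $H^*(F,A)\to H^*(X,A)$ is injective for every abelian group $A$.
\end{lem}

\begin{proof}
Since $G$ is connected, the limit Leray--Serre spectral sequence has second page $H^*(F,\Z)\otimes H^*(Y,\Z)$. This page is torsion-free. The sequence degenerates rationally, because every class in $H^*(Y,\Q)$ comes from $BT$ and so extends to $X_U$. Hence it degenerates integrally, which proves the first assertion. The others follow from the universal coefficient formula.
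\end{proof}

By Lemma \ref{lem:rational}, the map $H^*(BT,\Q)\to H^*(X,\Q)$ kills $H^{>0}(BG,\Q)$. It therefore factors through $c$. The Leray--Hirsch theorem now gives a canonical isomorphism of rings
\begin{equation}\label{eq:rational}
H^*(X,\Q)\simeq H^*(F,\Q)\otimes H^*(Y,\Q),
\end{equation}
under which the pullback of $\varphi\in H^*(BT,\Q)$ is $1\otimes c(\varphi)$. The right hand side does not involve $P$.

\begin{prop}\label{prop:flag}
The image of $H^*(X,\Z)$ in $H^*(F,\Q)\otimes H^*(Y,\Q)$ under \eqref{eq:rational} depends only on $\tau(P)$.
\end{prop}

\begin{proof}
Let $M\subset H^*(X,\Q)$ be the image of $K^0(X)\oplus K^1(X)$ under the Chern character. By Lemma \ref{lem:leray}, the limit Atiyah--Hirzebruch spectral sequence for $K^*(X)$ has a torsion-free second page, so it degenerates. Therefore a homogeneous class $z\in H^j(X,\Q)$ is integral if and only if $M$ contains an element of the form
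\[
z+(\text{terms of degree}>j).
\]
It thus suffices to show that $M$ depends only on $\tau(P)$.

Let $\wt T\subset\wt G$ be the preimage of $T$. It contains the maximal torus of $\Gsc$, and every character of that torus extends to $\wt T$. Hence we can choose, independently of $P$, elements
\[
y_i=\sum_\lambda n_{i,\lambda}[\lambda]\in\Z[X^*(\wt T)]
\]
whose images form a basis of $K^0(Y)$. Since $\wt T\to T\times S$ is an isogeny, every $\lambda\in X^*(\wt T)$ is uniquely a sum $\lambda'+\lambda''$ with $\lambda'\in X^*(T)_\Q$ and $\lambda''\in X^*(S)_\Q$.

Fix a preimage $b$ of $\tau(P)$. By Lemma \ref{lem:lift}, there is a topological lift $\wt P$ with class $b$. Its flag bundle is again $X_U$, so every $\lambda$ defines a topological line bundle $L_\lambda$ on $X_U$. A multiple of $\lambda$ lies in $X^*(T)\oplus X^*(S)$, and therefore
\[
c_1(L_\lambda)=\lambda''(b)\otimes1+1\otimes c(\lambda').
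\]
By the Leray--Hirsch theorem in $K$-theory, the classes $\sum_\lambda n_{i,\lambda}[L_\lambda]$ form a basis of $K^*(X)$ over $K^*(F)$. Applying Proposition \ref{prop:lattice}, we obtain
\[
M=\bigoplus_i H^*(F,\Z)\cdot\sum_\lambda n_{i,\lambda}\,e^{\lambda''(b)}\otimes e^{c(\lambda')}.
\]
This expression involves $P$ only through $b$, and the same $b$ can be used for all torsors with the given Tits class.
\end{proof}

\subsection{Characteristic classes}\label{ssec:proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The image of $x(P)$ in $H^j(X,A)$ is the pullback of $x|_{BT}$. So part (1) follows from Lemma \ref{lem:leray} and the vanishing of the odd cohomology of $BT$.

For part (2) we may assume that $A=\Q/\Z$, since $H^j(F,\Z/N)$ embeds in $H^j(F,\Q/\Z)$. Choose $\varphi\in H^j(BT,\Q)$ lifting $x|_{BT}$. Choose also $\xi,\xi'\in H^j(F,\Q)$ lifting $x(P)$ and $x(P')$. Let $X$ and $X'$ be the flag varieties of $P$ and $P'$. Then
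\[
\xi\otimes1-1\otimes c(\varphi)\in H^j(X,\Z),\qquad
\xi'\otimes1-1\otimes c(\varphi)\in H^j(X',\Z).
\]
The two lattices coincide by Proposition \ref{prop:flag}, so $(\xi-\xi')\otimes1\in H^j(X,\Z)$. A nonzero multiple of this class lies in $H^j(F,\Z)$. By Lemma \ref{lem:leray}, $\xi-\xi'$ is itself integral, that is, $x(P)=x(P')$.
\end{proof}

\section{Groups of types \texorpdfstring{$A$ and $C$}{A and C}}\label{sec:AC}

In this section $G=H/\mu_m$ with $H=\SL_n$ or $\Sp_n$. We first construct the classes $\wp_k$ and find their orders. Then we show that there are no other stable classes. In Section \ref{ssec:MU} we repeat the second argument in complex cobordism.

\subsection{Pontryagin powers}

We take $Z=\Gm$ in Construction \ref{constr:extension}, so that $\wt G=(H\times\Gm)/\mu_m$. This group has an $n$-dimensional representation $(h,z)\mapsto zh$ and a character $(h,z)\mapsto z^m$. The character identifies $S$ with $\Gm$. Let $c_1,\dots,c_n$ be the Chern classes of the representation, and let $l$ be the first Chern class of the character.

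The ring $H^*(BH,\Z)$ is a polynomial ring on Chern classes of the standard representation. The Leray--Hirsch theorem for $BH\to B\wt G\to BS$ therefore shows that $H^*(B\wt G,\Z)$ is torsion-free and generated by $l,c_1,\dots,c_n$. The restriction $\rho\colon H^*(B\wt G,\Q)\to H^*(BZ,\Q)=\Q[t]$ is given by
\begin{equation}\label{eq:rho}
\rho(l)=mt,\qquad \rho(c_j)=\binom nj t^j.
\end{equation}

Let $\wt P$ be a topological lift of a torsor $P$. Put
\[
a=l(\wt P)\in H^2(F,\Z),\qquad \theta=a/m\in H^2(F,\Q).
\]
The Tits class $\alpha$ of $P$ is the reduction of $a$ modulo $m$.

\begin{lem}\label{lem:center}
For every $\Phi\in H^*(B\wt G,\Q)$ we have $\Phi(\wt P)=\rho(\Phi)(\theta)$.
\end{lem}

\begin{proof}
As $\wt G\to G\times S$ is an isogeny, the ring $H^*(B\wt G,\Q)$ is generated by $l$ and $H^{>0}(BG,\Q)$. Both sides of the formula are ring homomorphisms that send $l$ to $a$. They also both kill $H^{>0}(BG,\Q)$: the left hand side by Lemma \ref{lem:rational}, and the right hand side because $Z\to G$ is trivial.
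\end{proof}

\begin{lem}\label{lem:kappa}
For every $k\ge1$ the classes $\kappa_k:=n\theta^k/k!$ and $g_k\theta^k/k!$ are integral.
\end{lem}

\begin{proof}
By Lemma \ref{lem:center}, the rank $n$ vector bundle associated with $\wt P$ has Chern character $ne^\theta$. So $\kappa_k$ is integral by Corollary \ref{cor:ch}. By the same corollary, $m^k\theta^k/k!=a^k/k!$ is integral. Finally, $g_k$ is an integral linear combination of $n$ and $m^k$.
\end{proof}

\begin{construction}\label{constr:pontryagin}
For a prime $p$ and $e\ge1$, the Pontryagin power is a natural operation
\[
H^{2i}(-,\Z/p^e)\longrightarrow H^{2pi}(-,\Z/p^{e+1})
\]
which takes the reduction of an integral class $u$ to the reduction of $u^p$; see \cite{Tho}. Choose integers $u_p$ with
\[
\frac1{km}\equiv\sum_{p\mid km}\frac{u_p}{p^{v_p(km)}}\pmod\Z.
\]
For $p\mid m$, start from the tautological class in $H^2(BG,\Z/p^{v_p(m)})$. Apply the Pontryagin power $v_p(k)$ times, and raise the result to the power $k/p^{v_p(k)}$. This gives a class in $H^{2k}(BG,\Z/p^{v_p(km)})$. Send it to $H^{2k}(BG,\Q/\Z)$ by $1\mapsto u_p/p^{v_p(km)}$. We define $\wp_k$ to be the sum of these classes over all $p\mid m$.
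\end{construction}

If $p\nmid m$, then $a^k/p^{v_p(k)}$ is integral by Corollary \ref{cor:ch}. Hence the primes omitted from the sum contribute nothing over $F$, and
\begin{equation}\label{eq:wp}
\wp_k(P)\equiv\frac{a^k}{km}=\frac{(k-1)!\,m^{k-1}}{g_k}\cdot\frac{g_k\theta^k}{k!}\pmod{H^{2k}(F,\Z)}.
\end{equation}

\begin{prop}\label{prop:order}
For every torsor $P$ we have $N_k\cdot\wp_k(P)=0$. There is a torsor $P_0$ over $F_0=\C(x_1,y_1,\dots,x_k,y_k)$ for which $\wp_k(P_0)$ has order exactly $N_k$.
\end{prop}

\begin{proof}
The number $N_k$ is the denominator of $(k-1)!\,m^{k-1}/g_k$. So the first assertion follows from \eqref{eq:wp} and Lemma \ref{lem:kappa}.

Since $g_k\mid m^k$, we can write $g_k=d_1\cdots d_k$ with $d_i\mid m$. Put
\[
a=\sum_{i=1}^k\frac m{d_i}\,(x_i,y_i)\in H^2(F_0,\Z).
\]
Its reduction modulo $m$ is the Brauer class of a tensor product of symbol algebras of degrees $d_1,\dots,d_k$. As $g_k\mid n$, this class is represented by a central simple algebra $D$ of degree $n$ and exponent dividing $m$.

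If $H=\SL_n$, the $\PGL_n$-torsor of $D$ lifts to $G$, because the obstruction is $m[D]=0$. If $H=\Sp_n$ and $m=2$, then $D$ has even degree and exponent at most $2$. It therefore carries a symplectic involution \cite[Chapter I]{KMRT}, which defines a $G$-torsor. If $m=1$ we take the trivial torsor. In each case we obtain a torsor $P_0$ with Tits class $a\bmod m$, after replacing $D$ by its opposite if the sign convention requires it.

By Lemma \ref{lem:lift}, the class $a$ belongs to a topological lift of $P_0$. The symbols $(x_i,y_i)$ have square zero, so
\[
\frac{g_k\theta^k}{k!}=(x_1,y_1,\dots,x_k,y_k).
\]
Taking iterated residues shows that this symbol has order $N$ in $H^{2k}(F_0,\Z/N)$ for every $N$. We conclude by \eqref{eq:wp}.
\end{proof}

\subsection{Differentiation along the center}

Multiplication $Z\times\wt G\to\wt G$ is a homomorphism. For any coefficient group $A$ it induces a map
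\[
H^*(B\wt G,A)\longrightarrow H^*(BZ\times B\wt G,A)=H^*(B\wt G,A)[t].
\]
Let $\partial$ be the coefficient of $t$ in this map. It lowers degrees by $2$ and is natural in $A$. It kills every class pulled back from $BG$, because the composite $Z\times\wt G\to\wt G\to G$ factors through the second projection. Restricting to $Z\times Z$ gives
\begin{equation}\label{eq:derivative}
\rho\circ\partial=\frac d{dt}\circ\rho.
\end{equation}

\begin{prop}\label{prop:upper}
Let $x\in H^{2k}(BG,\Q/\Z)$ with $k\ge1$. There is an integer $u$ such that $x(P)=u\cdot\wp_k(P)$ for all $F$ and $P$.
\end{prop}

\begin{proof}
Since $H^*(B\wt G,\Z)$ is torsion-free, the pullback of $x$ to $B\wt G$ lifts to a class $\Phi\in H^{2k}(B\wt G,\Q)$. Write $\rho(\Phi)=qt^k$ with $q\in\Q$. By Lemma \ref{lem:center}, $x(P)$ is represented by $q\theta^k$.

The class $\partial\Phi$ has image zero in $H^{2k-2}(B\wt G,\Q/\Z)$. So it is a polynomial in $l,c_1,\dots,c_n$ with integer coefficients. By \eqref{eq:rho} and \eqref{eq:derivative}, the number $kq$ is then an integral linear combination of the products
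\[
m^i\binom n{j_1}\cdots\binom n{j_s},\qquad i+j_1+\dots+j_s=k-1,\quad j_1,\dots,j_s\ge1.
\]
For $s=0$ the product is $m^{k-1}$. For $s\ge1$ it becomes divisible by $n$ after multiplication by $(k-1)!$, since $j_1!$ divides $(k-1)!$ and $n$ divides $j_1!\binom n{j_1}$. Thus
\[
kq=u\,m^{k-1}+w,\qquad u,w\in\Z,\quad n\mid(k-1)!\,w,
\]
where $u$ and $w$ do not depend on $P$. It follows that
\[
q\theta^k=u\cdot\frac{a^k}{km}+\frac{(k-1)!\,w}{n}\cdot\kappa_k.
\]
The second term is integral by Lemma \ref{lem:kappa}, and the first represents $u\cdot\wp_k(P)$ by \eqref{eq:wp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AC}]
By Proposition \ref{prop:upper} the class $\wp_k$ generates $H^{2k}_s(G,\Q/\Z)$, and by Proposition \ref{prop:order} its order is $N_k$.
\end{proof}

\subsection{Complex oriented theories}\label{ssec:MU}

Let now $G=\PGL_n$, so that $\wt G=\GL_n$ and $a=\kappa_1$. In this subsection $c_j$ denotes the Chern class in complex cobordism. For a monomial $c^I=c_1^{i_1}\cdots c_n^{i_n}$ we put $|I|=\sum_j j\,i_j$.

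We use two standard facts from \cite[Part II]{Ada}. First, for an $\MU$-module $E$, every class in $E^*(B\GL_n)$ is uniquely a series $\sum_Ie_Ic^I$ with $e_I\in E^*$. Second, the Chern--Dold character of the cobordism Chern class of the universal line bundle is the series $e(t)$ inverse to
\[
\log(z)=\sum_{i\ge1}[\C P^{i-1}]\,\frac{z^i}{i}.
\]
Restriction to $BZ$, followed by $\ch$, is therefore the homomorphism
\[
\Psi\colon\MU^*(B\GL_n)\longrightarrow(\MU^*\otimes\Q)[[t]],\qquad \Psi(c_j)=\binom nj e(t)^j.
\]

\begin{lem}\label{lem:hurwitz}
For $|I|>0$ there are unique elements $\lambda_k(c^I)\in\MU^*$, vanishing for $k<|I|$, such that
\[
\Psi(c^I)=\sum_{k\ge1}\lambda_k(c^I)\cdot\frac{n\,t^k}{k!}.
\]
\end{lem}

\begin{proof}
Let $R$ be the ring of power series all of whose derivatives at $0$ lie in $\MU^*$. The series $e'=1/\log'(e)$ is a power series in $e$ with coefficients in $\MU^*$. By induction the same holds for all higher derivatives of $e$, so $e\in R$.

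The derivative of $e^j/j!$ is $e'\cdot e^{j-1}/(j-1)!$, so induction on $j$ gives $e^j/j!\in R$. Since $n$ divides $j!\binom nj$ for $j\ge1$, we get $\Psi(c_j)\in nR$, and hence $\Psi(c^I)\in nR$. This series is divisible by $t^{|I|}$. Uniqueness holds because $\MU^*$ is torsion-free.
\end{proof}

We put $\lambda_k(1)=0$ and extend $\lambda_k$ to $E^*(B\GL_n)$ by the formula $\lambda_k(\sum_I e_Ic^I)=\sum_I e_I\lambda_k(c^I)$. The last sum is finite.

\begin{proof}[Proof of Theorem \ref{thm:MU}]
Write the pullback of $x$ to $B\GL_n$ as $\sum_{|I|>0}e_Ic^I$, and denote it again by $x$. Let $\wt P$ be a topological lift of $P$. By Lemma \ref{lem:center}, the character of $c^I(\wt P)$ is $\Psi(c^I)(\theta)$. By Proposition \ref{prop:lattice} and Lemma \ref{lem:kappa}, this means that
\[
c^I(\wt P)=\sum_k\kappa_k\otimes\lambda_k(c^I)\quad\text{in }\MU^*(F)=H^*(F,\Z)\otimes\MU^*.
\]
Only finitely many terms of the series $x$ contribute on $U$. With the identification of Corollary \ref{cor:modules} we therefore have
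\begin{equation}\label{eq:MUvalue}
x(P)=\sum_{k\ge1}\kappa_k\otimes\lambda_k(x).
\end{equation}

Consider the composite $S^2\times B\GL_n\to BZ\times B\GL_n\to B\GL_n$, where $S^2\to BZ$ is the standard generator of $\pi_2$. Pullback along it has the form $y\mapsto y+\sigma\cdot\partial y$, where $\sigma\in\wt{\MU}{}^2(S^2)$ is the suspension class. As before, $\partial x=0$, and in cobordism $\Psi\circ\partial=\frac d{dt}\circ\Psi$. Comparing coefficients gives
\[
\lambda_k(\partial c^I)=\lambda_{k+1}(c^I)\qquad(k\ge1).
\]
The series $\partial c^I$ involves only monomials $c^J$ with $|J|\ge|I|-1$, so this identity extends term by term to $E^*(B\GL_n)$. We conclude that $\lambda_{k+1}(x)=\lambda_k(\partial x)=0$ for all $k\ge1$. Thus \eqref{eq:MUvalue} reduces to
\[
x(P)=a\otimes\lambda_1(x).
\]

The element $\lambda_1(x)$ is the coefficient of $c_1$ in $x$. Equivalently, it is the restriction of $x$ to the generator of $\pi_2(B\GL_n)$, and this generator maps to a generator of $\pi_2(B\PGL_n)$. If $\lambda_1(x)=0$, then $x(P)=0$ for all $P$.

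Conversely, take the torsor $P_0$ of Proposition \ref{prop:order} for $k=1$, with $a=(x_1,y_1)$. This class has order $N$ modulo every $N$, so $H^2(F_0,\Z)/\Z a$ is torsion-free. Hence $a\otimes\lambda_1(x)=0$ implies $\lambda_1(x)=0$.

The last assertion of the theorem is the case of the Eilenberg--MacLane spectrum of $A$.
\end{proof}

\section{Applications}\label{sec:applications}

In this section we draw consequences for rationality problems and for the \'etale cohomology of flag varieties over function fields.

\subsection{Unramified classes}

A class in $H^j(F,\Q/\Z)$ is \emph{unramified} if its residues vanish at all discrete valuations of $F$ that are trivial on $\C$. A nonzero unramified class of positive degree shows that $F$ is not stably rational.

\begin{cor}
Let $G$ be a simple group of type $A$ or $C$, and let $V$ be a generically free representation of $G$. For $j>0$, the image of $H^j(BG,\Q/\Z)$ in $H^j(\C(V)^G,\Q/\Z)$ contains no nonzero unramified class.
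\end{cor}

\begin{proof}
By Theorem \ref{thm:general} we may assume that $j=2k$. Suppose that the image of $x\in H^{2k}(BG,\Q/\Z)$ is unramified. Choose a dense open subset $V^\circ\subset V$ that is a $G$-torsor over a smooth variety $W^\circ$, and let $W$ be a smooth compactification of $W^\circ$. By the Gersten resolution \cite{BO}, an unramified class is the same as a global section of the Zariski sheaf $\mathcal H^{2k}(\Q/\Z)$ on $W$. Over $W^\circ$ our section is given by the characteristic class $x$.

The torsor $P_0$ of Proposition \ref{prop:order} is pulled back from an $F_0$-point of $W^\circ$, since $V^\circ\to W^\circ$ is versal. As $W$ is proper, this point extends to every discrete valuation ring of $F_0$ containing $\C$. Hence $x(P_0)$ is unramified. The field $F_0$ is rational, so $x(P_0)=0$. By Propositions \ref{prop:order} and \ref{prop:upper}, evaluation on $P_0$ is injective on $H^{2k}_s(G,\Q/\Z)$. So $x$ is stably trivial.
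\end{proof}

\begin{rem}\label{rem:RST}
Rost, Serre and Tignol \cite{RST} extract a $4$-fold Pfister form from the trace form of a central simple algebra of degree $4$. It defines a nonzero cohomological invariant of $\PGL_4$ of degree $4$. By Theorem \ref{thm:MU}, this invariant does not come from $H^4(B\PGL_4,\Q/\Z)$. So the corollary does not exclude unramified classes of a different origin.
\end{rem}

\subsection{\'Etale cohomology of flag varieties}

\begin{cor}
Let $P$ be a torsor over $F$ under a connected semisimple group $G$, and consider the $F$-variety $X_F=P/B$. Up to isomorphism, the $H^*(F,\Z/N)$-algebra $H^*_{\text{\'et}}(X_F,\Z/N)$ depends only on $\tau(P)$. If $\tau(P)=0$, it is isomorphic to $H^*(F,\Z/N)\otimes H^*(G/B,\Z)$.
\end{cor}

\begin{proof}
By the comparison theorem, passage to the limit over $U$, and Lemma \ref{lem:leray}, this algebra is $H^*(X,\Z)\otimes\Z/N$. Since \eqref{eq:rational} is an isomorphism of $H^*(F,\Q)$-algebras, the first assertion follows from Proposition \ref{prop:flag}. For the second, compare $P$ with the trivial torsor.
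\end{proof}

\end{document}
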